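\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Nm}{\mathrm{N}_{F/\Q}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
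\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Characters do not separate the points of $C^*(\SL_n(\Z))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n = 8$ and $n \geq 11$, we show that the full C*-algebra of $\SL_n(\Z)$ has simple purely infinite ideals. As a result, the characters of $\SL_n(\Z)$, finite and infinite together, miss a non-empty open subset of its primitive ideal space. For $n = 10$ and $n \geq 13$ we also construct an isolated infinite character of type II.
\end{abstract}

\maketitle

\section{Introduction}

Bekka \cite{Be07} classified the finite characters of $\Gamma = \SL_n(\Z)$, $n \geq 3$, and deduced that there are too few of them to separate the points of the full C*-algebra $C^*(\Gamma)$. The classical remedy is to allow infinite traces. A factorial unitary representation $\pi$ is called \emph{traceable} if $\pi(\Gamma)''$ has a faithful normal semi-finite trace $\tau$ such that $0 < \tau(\pi(x)) < \infty$ for some positive $x \in C^*(\Gamma)$. The weight $\tau \circ \pi$ is then a \emph{character}, finite or infinite.

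For connected Lie groups this is exactly the right notion: Puk\'anszky \cite{Pu74} proved that $\pi \mapsto \ker \pi$ is a bijection from the characters, up to scaling, onto the primitive ideals. Characters have accordingly been studied as a dual object for discrete groups too, see \cite{Gu63, BH20}. The map to the primitive ideal space $\Prim(\Gamma)$ need no longer be bijective, but one may hope that its image is dense. This means that characters separate the points of $C^*(\Gamma)$, so that they determine the norm of every element. It holds for all amenable groups, because the canonical trace is faithful, and for all free products $\Lambda \ast \Z$ (Remark \ref{free}).

For linear groups, attention has gone to the existence of infinite characters. Answering a question of Rosenberg \cite{Ro89}, Bekka \cite{Be18} found infinite characters of type I on $\GL_n(\Q)$ and on $\SL_n(\Z)$. Boutonnet \cite{Bo21} then found uncountably many of type II on $\SL_n(\Z)$. We show here that, for large $n$, no construction can produce enough of them: there is a non-empty open subset of $\Prim(\SL_n(\Z))$ which contains the kernel of no character. We are not aware of an earlier example of a linear group with this property.

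The arguments of \cite{Be18, Bo21} analyze particular induced representations, and so describe subquotients of $C^*(\Gamma)$. To rule out all characters we have to compute an ideal, which requires control over every representation near a given one. This control comes from the following local rigidity statement.

Let $F \subset \R$ be a totally real number field of degree $r \geq 2$, with ring of integers $\cO$. For a countable subgroup $\Lambda$ of a locally compact group $G$, let $\iota: C^*(\Lambda) \to \cM(C^*(G))$ be the natural morphism into the multiplier algebra.

\begin{prop}\label{rigid}
Let $d \geq 3$ and $k \geq 0$. Let $G$ be a locally compact group containing $G^\circ = \Mat_{d,k}(\R) \rtimes \SL_d(\R)$ as an open subgroup, and let $\Lambda < G$ be a countable dense subgroup with $\Lambda \cap G^\circ = \Mat_{d,k}(\cO) \rtimes \SL_d(\cO)$. Then $\iota$ maps some ideal of $C^*(\Lambda)$ isomorphically onto $C^*(G)$.
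\end{prop}

For instance, the whole unitary dual of $\SL_3(\R)$ is an open subset of the unitary dual of $\SL_3(\Z[\sqrt 2])$. Near the trivial representation, statements of this kind are Cornulier's \emph{resolutions} \cite{Co06}, which go back to Margulis. Our proof combines the method of Burger and Shalom for relative property (T) \cite{Bu91, Sh99} with a theorem of Ershov and Jaikin-Zapirain \cite{EJ10}, applied to a ring of null sequences.

By restriction of scalars, groups $\Lambda$ as above occur in parabolic subgroups of $\SL_n(\Z)$. We prove that part of the ideal $C^*(G)$ induces to an ideal of $C^*(\SL_n(\Z))$. This realizes the unitary duals of a family of disconnected Lie groups as open subsets of the dual of $\SL_n(\Z)$, see Theorem \ref{open}. Mackey's theory then gives our main result. We write $\cK$ for the algebra of compact operators on $\ell^2(\N)$.

\begin{thm}\label{main}
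Let $\Gamma = \SL_n(\Z)$.
\begin{enumerate}
\item If $n = 8$ or $n \geq 11$, then $C^*(\Gamma)$ has infinitely many ideals which are simple, nuclear and purely infinite.
\item If $n = 10$ or $n \geq 13$, then $C^*(\Gamma)$ has an ideal isomorphic to $A_\theta \ot \cK$, where $A_\theta$ is an irrational rotation algebra.
\end{enumerate}
\end{thm}

The ideals in (1) are explicit. They are stabilized crossed products for actions of $\PSL_2(\Z)$ or $\PGL_2(\Z)$ on circle bundles over the projective line, and there is one for each real quadratic field.

\begin{cor}\label{characters}
Let $\Gamma = \SL_n(\Z)$.
\begin{enumerate}
\item If $n = 8$ or $n \geq 11$, there is a non-zero projection in $C^*(\Gamma)$ which vanishes in every traceable representation. Moreover, $\Prim(\Gamma)$ has infinitely many isolated points which are not kernels of traceable representations.
\item If $n = 10$ or $n \geq 13$, there is a traceable representation $\pi$ of type II$_\infty$ whose kernel is an isolated point of $\Prim(\Gamma)$. Every traceable representation which weakly contains $\pi$ is quasi-equivalent to $\pi$.
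\end{enumerate}
\end{cor}

Simple purely infinite \emph{quotients} of full group C*-algebras are known in many cases, see for example \cite{FG26}. They do not prevent characters from separating points, and neither do purely infinite subalgebras, as Remark \ref{free} shows.

Our method needs both unipotent elements and enough room for a number field. We do not know whether characters separate points for $\SL_3(\Z)$, for $\GL_n(\Q)$, or for co-compact lattices of higher rank.

\section{Preliminaries}

Representations are unitary, ideals are closed and two-sided, and crossed products are full. The \emph{state} of a unit vector $\xi$ is $x \mapsto \langle \pi(x)\xi,\xi\rangle$. For a discrete group, the weak* topology on states is that of pointwise convergence on the group.

We denote by $\sigma_1,\dots,\sigma_r$ the real embeddings of $F$, with $\sigma_1$ the inclusion. The ring $\cO$ is always given the topology induced by $\R$, in which it is dense. By Dirichlet's theorem we may fix a unit $u_0 \in \cO^\times$ such that $|u_0| < 1$ and $|\sigma_j(u_0)| > 1$ for $j \geq 2$.

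\subsection{Ideals and induction}

We use the following standard facts, see \cite{Wi07, BGR77}. All groups and spaces are second countable and locally compact.
\begin{itemize}
\item Morita equivalent separable C*-algebras are stably isomorphic. Their ideals correspond bijectively, and corresponding ideals are Morita equivalent.
\item If $V$ is abelian, then $C^*(V \rtimes \Delta) = C_0(\widehat V) \rtimes \Delta$. If $\Omega \subset \widehat V$ is an open orbit with stabilizer $S$, then the ideal $C_0(\Omega) \rtimes \Delta$ is Morita equivalent to $C^*(S)$.
\item If a discrete group $\Theta$ acts on $Y$ and a normal subgroup $Z$ acts freely and properly, then $C_0(Y) \rtimes \Theta$ is Morita equivalent to $C_0(Y/Z) \rtimes (\Theta/Z)$.
\end{itemize}

\begin{lem}\label{induce}
Let $Q$ be a subgroup of infinite index in a countable group $\Gamma$. Let $J$ be an ideal of $C^*(Q) \subset C^*(\Gamma)$ such that $JgJ = 0$ for all $g \in \Gamma \setminus Q$. Then the ideal of $C^*(\Gamma)$ generated by $J$ is isomorphic to $J \ot \cK$.
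\end{lem}
\begin{proof}
This ideal is the closed span of the elements $sxt^{-1}$, where $x \in J$ and $s,t$ run over representatives for $\Gamma/Q$. By assumption $(sxt^{-1})(s'x't'^{-1}) = \delta_{t,s'}\, sxx't'^{-1}$. So, with $E_{s,t}$ the matrix units, $x \ot E_{s,t} \mapsto sxt^{-1}$ extends to a morphism from $J \ot \cK$ onto the ideal. It is injective because it is injective on $J \ot E_{s,s}$.
\end{proof}

\subsection{Continuous vectors}

Let $\Lambda$ be a subgroup of a locally compact group $G$, with the induced topology, and let $(\pi,H)$ be a representation of the abstract group $\Lambda$. A vector $\xi$ is \emph{continuous} if $\pi(g)\xi \to \xi$ as $g \to e$ in $\Lambda$. The continuous vectors form a closed subspace, which is invariant under $\pi(\Lambda)$ and under $\pi(\Lambda)'$. If $\Lambda$ is dense, the representation on this subspace extends to a continuous representation of $G$, still denoted by $\pi$. We need a classical form of the mean ergodic theorem.

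\begin{lem}\label{convex}
Let $P$ be the projection onto the continuous vectors. For every $\xi \in H$ and every neighborhood $W$ of $e$ in $\Lambda$, the vector $P\xi$ lies in the closed convex hull $C_W$ of $\pi(W)\xi$.
\end{lem}
\begin{proof}
Let $\eta$ be the element of minimal norm in $\bigcap_W C_W$. By weak compactness, $\dist(0,C_W)$ increases to $\|\eta\|$ as $W$ shrinks. For $g \in W$, both $\eta$ and $\pi(g)\eta$ lie in $C_{W^2}$, so the parallelogram identity gives
\[\|\pi(g)\eta - \eta\|^2 \leq 4\big(\|\eta\|^2 - \dist(0,C_{W^2})^2\big).\]
Hence $\eta = P\eta$. But $P\eta$ lies in the closed convex hull of $\pi(W)P\xi$ for every $W$, and these sets shrink to $P\xi$. So $\eta = P\xi$.
\end{proof}

\subsection{Elementary matrices}

Fix $d \geq 3$ and $k \geq 0$. View $G^\circ = \Mat_{d,k}(\R) \rtimes \SL_d(\R)$ as the group of matrices in $\SL_{d+k}(\R)$ whose last $k$ rows are those of the identity. A \emph{root} is a pair $\alpha = (i,j)$ with $1 \leq i \leq d$, $1 \leq j \leq d+k$ and $i \neq j$. We write $e_\alpha(t)$ or $e_{ij}(t)$ for the corresponding elementary matrices.

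\begin{lem}\label{Gauss}
There is an integer $\ell$ such that, for every $\delta > 0$, the products of $\ell$ matrices $e_\alpha(t)$ with $|t| \leq \delta$ form a neighborhood of $e$ in $G^\circ$.
\end{lem}
\begin{proof}
By Gaussian elimination, an element close to $e$ is the product of a lower unipotent, a diagonal and an upper unipotent element of $G^\circ$, all close to $e$. The unipotent factors are products of boundedly many small elementary matrices. For the diagonal factor, use the identity
\[\diag(s,s^{-1}) = e_{12}(a)\,e_{21}(b)\,e_{12}(-a/s)\,e_{21}(-bs), \qquad s = 1+ab,\]
with $|a| = |b| = |s-1|^{1/2}$.
\end{proof}

\begin{lem}\label{Steinberg}
Let $\pi$ be a representation of $\SL_d(\cO)$ whose restriction to each $e_{ij}(\cO)$ is continuous. Then $\pi$ extends to a continuous representation of $\SL_d(\R)$.
\end{lem}
\begin{proof}
Extend each $t \mapsto \pi(e_{ij}(t))$ to $\R$. The Steinberg relations persist by continuity, and we get a representation $\tilde\pi$ of the Steinberg group $\mathrm{St}_d(\R)$. The kernel of $\mathrm{St}_d(\R) \to \SL_d(\R)$ is generated by the symbols $\{s,t\}$, $s,t \in \R^*$, which are central, bimultiplicative and satisfy $\{s,-s\} = 1$, see \cite[\S 9]{Mi71}. A symbol is a fixed word in generators whose parameters depend continuously on $(s,t)$, so $\tilde\pi(\{s,t\})$ is strongly continuous in $(s,t)$.

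For $z > 0$ we have $\{z,-1\} = \{\sqrt z,-1\}^2 = 1$, and likewise $\{-1,z\} = 1$. Therefore $\{z,z\} = 1$, and $\{z^p,z^q\} = 1$ for all $p,q \in \Z$. By density, $\tilde\pi(\{s,t\}) = 1$ for all $s,t > 0$. Finally $\{-1,-1\}$ is a word with integer parameters which is trivial in $\SL_d(\Z)$, so $\tilde\pi$ kills it too.

Thus $\tilde\pi$ factors through $\SL_d(\R)$. It is continuous by Lemma \ref{Gauss}. It extends $\pi$ because elementary matrices generate $\SL_d(\cO)$ \cite{BMS67}.
\end{proof}

We will apply the next result to a group which is not finitely generated.

\begin{thm}[{\cite[Theorem 5.5]{EJ10}}]\label{EJ}
Let $\sG$ be a group generated by six abelian subgroups $X_{ab}$, $a \neq b \in \{1,2,3\}$. Assume that, whenever $\{a,b,c\} = \{1,2,3\}$, the group $X_{ab}$ commutes with $X_{ac}$ and with $X_{cb}$, and $[X_{ab},X_{bc}] = X_{ac}$. Then there is $\kappa > 0$ such that, for every representation $(\pi,H)$ of $\sG$ and every $\xi \in H$,
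\[\kappa \dist(\xi,H^{\sG}) \leq \sup\Big\{\|\pi(g)\xi - \xi\| \;:\; g \in \bigcup X_{ab}\Big\}.\]
\end{thm}

\section{Proof of the main results}

\subsection{Local rigidity}

We first treat one root subgroup at a time.

\begin{lem}\label{Burger}
Let $\xi_0$ be a unit vector in a continuous representation $\pi_0$ of $\R^2 \rtimes \SL_2(\R)$, and let $\eps > 0$. There are $R > 0$ and an open neighborhood $\cU$ of the state of $\xi_0$ in the state space of $C^*(\cO^2 \rtimes \SL_2(\cO))$ with the following property. If $\xi$ is a unit vector in a representation $\pi$ and its state lies in $\cU$, then there is a vector $\eta$ such that
\[\|\xi - \eta\| \leq \eps \quad \text{and} \quad \|\pi(b)\eta - \eta\| \leq R|b| \ \text{ for all } b \in \cO^2.\]
\end{lem}
\begin{proof}
To $z = (z_1,\dots,z_r) \in (\R^2)^r$ associate the character $b \mapsto \exp(i\sum_j \langle z_j,\sigma_j(b)\rangle)$ of $\cO^2$. This defines a covering map $p$ from $(\R^2)^r$ onto the dual torus. It is injective on the plane $E = \{z_2 = \dots = z_r = 0\}$, since $\cO$ is dense in $\R$. Let $\SL_2(\cO)$ act on $z_j$ through $\sigma_j$. Up to the automorphism $s \mapsto (s^{T})^{-1}$, this action covers the dual action.

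Put $\eps_1 = \eps^2/11$. Take for $a$ a power of $u_0$ so high that $|\sigma_j(a)| \geq 3$ for $j \geq 2$, and that $\|\pi_0(s)\xi_0 - \xi_0\| < \eps_1$ for all $s$ in
\[\Phi = \{e,\ e_{12}(\pm a),\ e_{21}(\pm a)\}.\]
By continuity of $\pi_0$, the spectral measure of $\xi_0$ for $\cO^2$ is carried by $p(E)$. Choose $R$ such that it gives mass $> 1 - \eps_1$ to $p(B)$, where $B \subset E$ is the open ball of radius $R$. The local homeomorphism $p$ is injective on the compact set $\Phi \overline B \subset E$, hence on an open neighborhood $Y$ of this set in $(\R^2)^r$. Choose an open set $Y_0 \subset (\R^2)^r$ with $Y_0 \cap E = B$ and $\Phi Y_0 \subset Y$.

Define $\cU$ by the following conditions on $\xi$ and its spectral measure $\mu$:
\[\|\pi(s)\xi - \xi\| < \eps_1 \ \text{ for } s \in \Phi, \qquad \mu(p(Y_0)) > 1 - \eps_1.\]
They are open conditions, because $p(Y_0)$ is open, and $\xi_0$ satisfies them.

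Assume they hold, and let $\nu$ be the lift to $Y$ of $\mu|_{p(Y)}$. As $\Phi$ is stable under inversion and transposition, $\nu(sZ) \geq \nu(Z) - 2\eps_1$ for every $s \in \Phi$ and every Borel set $Z \subset Y_0$. For $z \notin E$, let $(x,y)$ be the first non-zero vector among $z_2,\dots,z_r$. Cover the complement of $E$ by the sets $A_1 = \{|x| \leq |y|\}$ and $A_2 = \{|y| \leq |x|\}$. Then $e_{12}(a)A_1$ and $e_{12}(-a)A_1$ are disjoint subsets of $A_2$, and so
\[2\nu(A_1 \cap Y_0) - 4\eps_1 \leq \nu(A_2) \leq \nu(A_2 \cap Y_0) + \eps_1.\]
Using $e_{21}(\pm a)$ we get the same inequality with $A_1$ and $A_2$ exchanged. Adding the two gives $\nu(Y_0 \setminus E) \leq 10\eps_1$, that is, $\mu(p(B)) > 1 - \eps^2$. The image $\eta$ of $\xi$ under the spectral projection of $p(B)$ has the required properties.
\end{proof}

Next we put the roots together. Given a representation of $\Lambda^\circ = \Mat_{d,k}(\cO) \rtimes \SL_d(\cO)$, denote by $P$ the projection onto its continuous vectors, and by $P_\alpha$ the projection onto the vectors which are continuous for $e_\alpha(\cO)$.

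\begin{lem}\label{synthesis}
There is a constant $C$ such that, for every representation $(\pi,H)$ of $\Lambda^\circ$ and every $\xi \in H$,
\[\|\xi - P\xi\| \leq C \max_\alpha \|\xi - P_\alpha\xi\|.\]
\end{lem}
\begin{proof}
Write $\eps$ for the maximum on the right, and assume first that $k = 0$.

Let $\mathfrak a$ be the ring of sequences in $\cO$ which tend to $0$. Every element of $\mathfrak a$ is a product of two elements of $\mathfrak a$. Indeed $a_j = u_0^{m_j}\cdot u_0^{-m_j}a_j$, and both factors tend to $0$ if $m_j \to \infty$ slowly enough. Hence
\begin{equation}\label{commutator}
[e_{ij}(\mathfrak a),e_{jl}(\mathfrak a)] = e_{il}(\mathfrak a) \quad \text{for distinct } i,j,l.
\end{equation}
Let $\sG < \SL_d(\cO)^\N$ be the group generated by all $e_\alpha(\mathfrak a)$. It acts on the ultrapower $H^\omega \supset H$, for a fixed free ultrafilter $\omega$ on $\N$. The vectors of $H$ fixed by $\sG$ are exactly those of $H_0 = \bigcap_\alpha P_\alpha H$.

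{\bf Claim 1.} $H_0 = PH$.

For $b \in \cO$, conjugation by the constant sequence $e_{ij}(b)$ sends $e_\alpha(\mathfrak a)$ into $\sG$. This follows from the Steinberg relations if $\alpha \neq (j,i)$, and then from \eqref{commutator} if $\alpha = (j,i)$. So $\SL_d(\cO)$ normalizes $\sG$ and preserves $H_0$. By Lemma \ref{Steinberg}, $H_0 \subset PH$. The other inclusion is clear.

{\bf Claim 2.} Every element of $\sG$ moves $\xi$ by at most $C_0\eps$, for a constant $C_0$ independent of $\pi$ and $\xi$.

Partition $\{1,\dots,d\}$ into three non-empty sets $I_1,I_2,I_3$, and let $X_{ab}$ be generated by the groups $e_{ij}(\mathfrak a)$ with $i \in I_a$ and $j \in I_b$. By \eqref{commutator}, Theorem \ref{EJ} applies to $\sG$. An element of $e_\alpha(\mathfrak a)$ fixes $P_\alpha\xi$, so it moves $\xi$ by at most $2\eps$. Thus an element of $X_{ab}$ moves $\xi$ by at most $2d^2\eps$, and $\xi$ is within $2d^2\eps/\kappa$ of a $\sG$-fixed vector of $H^\omega$. This proves the claim with $C_0 = 4d^2/\kappa$.

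Now take roots $\alpha_1,\dots,\alpha_N$ and put $\eta = P_{\alpha_1}\cdots P_{\alpha_N}\xi$. Let $j \geq 1$. Applying Lemma \ref{convex} $N$ times, we see that $\eta$ lies in the closed convex hull of the vectors $\pi(g)\xi$, where $g = e_{\alpha_1}(t_1)\cdots e_{\alpha_N}(t_N)$ with $t_i \in \cO$ and $|t_i| < 1/j$. So some product $g_j$ of this form satisfies $\|\pi(g_j)\xi - \xi\| \geq \|\eta - \xi\| - 1/j$. The sequence $(g_j)$ belongs to $\sG$, and Claim 2 gives $\|\eta - \xi\| \leq C_0\eps$.

Let $T$ be the average of the projections $P_\alpha$. By convexity, $\|T^N\xi - \xi\| \leq C_0\eps$ for all $N$. Since $T^N$ converges strongly to the projection onto $H_0$, Claim 1 gives $\|P\xi - \xi\| \leq C_0\eps$.

For general $k$, let $P'$ and $P''$ be the projections onto the vectors which are continuous for $\SL_d(\cO)$ and for $\Mat_{d,k}(\cO)$, respectively. Then $P''$ is the product of the $dk$ commuting projections $P_{(i,j)}$, $j > d$. It commutes with $\pi(\SL_d(\cO))$, hence with $P'$, and $P = P'P''$. So $C = C_0 + dk$ works.
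\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Put $B = C^*(G)$. Since $G^\circ$ is open, a representation of $\Lambda$ has the same continuous vectors as its restriction to $\Lambda^\circ$.

{\bf Claim.} For every state $\varphi$ of $B$, there are $f \in B$ and an open neighborhood $\cU$ of $\varphi \circ \iota$ in the state space of $C^*(\Lambda)$, such that $|\langle \pi(f)P\xi,P\xi\rangle| \geq 1/2$ for every representation $\pi$ of $\Lambda$ and every unit vector $\xi$ whose state lies in $\cU$.

Let $\eps > 0$. Given a root $(i,j)$, choose $i' \leq d$ different from $i$ and $j$. The groups $e_{ij}(\cO)$ and $e_{i'j}(\cO)$, with the copy of $\SL_2(\cO)$ in the coordinates $i,i'$, generate a copy of $\cO^2 \rtimes \SL_2(\cO)$. Apply Lemma \ref{Burger} to each of these finitely many subgroups. We obtain $\cU$ and $\delta > 0$ such that, when the state of $\xi$ lies in $\cU$, every root $\alpha$ satisfies
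\[\|\xi - P_\alpha\xi\| \leq \eps, \qquad \|\pi(e_\alpha(t))\xi - \xi\| \leq 3\eps \ \text{ for } t \in \cO,\ |t| \leq \delta.\]
By Lemma \ref{synthesis}, $\|P\xi\| \geq 1 - C\eps$. The second inequality also holds for $P\xi$, and then by density for all real $t$ with $|t| \leq \delta$. By Lemma \ref{Gauss}, there is a neighborhood $W$ of $e$ in $G$, depending only on $\delta$, whose elements move $P\xi$ by at most $3\ell\eps$. Take for $f$ a probability density supported in $W$. As $C$ and $\ell$ do not depend on $\eps$, the claim holds when $\eps$ is small enough.

Let $\pi_s$ be the direct sum of all cyclic representations of $\Lambda$ without non-zero continuous vectors. It has no non-zero continuous vector either. Consider the ideal
\[J = \{x \in C^*(\Lambda) \;:\; \iota(x) \in B \text{ and } \pi_s(x) = 0\}.\]
Every representation of $C^*(\Lambda)$ is the sum of one which factors through $\iota$ and one which is weakly contained in $\pi_s$. So $\iota$ is injective on $J$. The closed subspace $\iota(J) \subset B$ is stable under left and right multiplication by $\Lambda$, hence by $G$. It is therefore an ideal of $B$.

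Suppose that $\iota(J) \neq B$. Take a state $\varphi$ of $B$ vanishing on $\iota(J)$, and let $f$ and $\cU$ be as in the claim. Let $\sigma$ be a representation of $\cM(B)$ with kernel $B$. Then $(\sigma \circ \iota) \oplus \pi_s$ has kernel $J$, so $\varphi \circ \iota$ is a limit of vector states of an infinite multiple of this representation. Thus $\cU$ contains a state $\chi \circ \iota + \psi$, where $\chi$ is a positive functional on $\cM(B)$ vanishing on $B$, and $\psi$ is a positive vector functional of a multiple of $\pi_s$.

The algebra $\cM(B)$ acts faithfully in the universal representation of $B$. Hence $\chi$ is a weak* limit of positive vector functionals $\chi_i$ of continuous representations of $G$, with $\chi_i(1) = \chi(1)$. Eventually $\chi_i \circ \iota + \psi \in \cU$. This is the state of a vector $\xi$ for which $P\xi$ defines $\chi_i$, so the claim gives $|\chi_i(f)| \geq 1/2$. But $\chi_i(f) \to \chi(f) = 0$, a contradiction.
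\end{proof}

\subsection{Open subsets of the dual of $\SL_n(\Z)$}

Fix integers $d \geq 3$ and $1 \leq k < d$, and an integer $m$ which is either $0$ or at least $3$. Put
\[n = m + rd + k, \qquad \Gamma = \SL_n(\Z).\]
Using a $\Z$-basis of $\cO$, identify $\Z^n$ with $\Z^m \oplus \cO^d \oplus \Z^k$. Let $L = \Z^m \oplus \cO^d$, and let $\rho: L \to \R^d$ be the projection onto $\cO^d$ followed by the inclusion $\cO^d \subset \R^d$. We extend $\rho$ to a linear surjection $L_\R = L \ot \R \to \R^d$.

Let $Q < \Gamma$ be the subgroup of block matrices
\[g = \begin{pmatrix} * & * & * \\ 0 & h & b \\ 0 & 0 & \gamma \end{pmatrix}, \qquad h \in \GL_d(\cO),\ b \in \Mat_{d,k}(\cO),\ \gamma \in \GL_k(\Z).\]
Equivalently, $Q$ consists of the elements $g \in \Gamma$ such that $gL = L$ and $\rho \circ g = h \circ \rho$ on $L$ for some $h \in \GL_d(\R)$. It has infinite index in $\Gamma$.

Let $\Delta$ be the group of pairs $(h,\gamma) \in \GL_d(\R) \times \GL_k(\Z)$ such that $\det h \in \cO^\times$. If $m = 0$, we also require that $\Nm(\det h)\det\gamma = 1$. We make $\Delta$ into a Lie group by declaring $\SL_d(\R)$ to be an open subgroup. Put $G = \Mat_{d,k}(\R) \rtimes \Delta$, for the action $b \mapsto hb\gamma^{-1}$. Keeping only the lower right $(d+k) \times (d+k)$ corner $\left(\begin{smallmatrix} h & b \\ 0 & \gamma \end{smallmatrix}\right)$ of $g$ defines a morphism $Q \to G$. Its image $\Lambda$ satisfies the assumptions of Proposition \ref{rigid}.

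The kernel of $Q \to G$ is $N = \Mat_{m,n-m}(\Z) \rtimes \SL_m(\Z)$. This group is trivial if $m = 0$. If $m \geq 3$, it is the setwise product of $n-m$ copies of the Kazhdan group $\Z^m \rtimes \SL_m(\Z)$, so it has property (T), see \cite{BHV08}. The Kazhdan projection of $N$ is central in $C^*(Q)$ and cuts out a direct summand $C^*(\Lambda)$.

Identify the dual of $\Mat_{d,k}(\R)$ with $\Mat_{k,d}(\R)$ by the pairing $\exp(2\pi i \Tr(yb))$. The dual action is $y \mapsto \gamma y h^{-1}$. The set $\Omega$ of matrices of rank $k$ is open, and $\SL_d(\R)$ acts transitively on it because $k < d$. The stabilizer of $(1_k \ 0) \in \Omega$ is
\begin{equation}\label{stabilizer}
S = \left\{ (h,\gamma) \in \Delta \;:\; h = \begin{pmatrix} \gamma & 0 \\ c & D \end{pmatrix},\ c \in \Mat_{d-k,k}(\R),\ D \in \GL_{d-k}(\R) \right\}.
\end{equation}
Proposition \ref{rigid} now gives a chain of ideals
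\[J_F := C_0(\Omega) \rtimes \Delta \ \subset\ C^*(G) \ \subset\ C^*(\Lambda) \ \subset\ C^*(Q).\]

\begin{thm}\label{open}
The ideal of $C^*(\Gamma)$ generated by $J_F$ is isomorphic to $C^*(S) \ot \cK$. For fixed $m,r,d,k$, the ideals associated with distinct fields $F$ have zero intersection.
\end{thm}
\begin{proof}
Let $F' \subset \R$ be another totally real field of degree $r$, possibly equal to $F$, and denote with a prime the objects attached to it. The sublattice $L \subset \Z^n$ is the same for both fields. Let $(\pi,H)$ be any representation of $\Gamma$, and let $H_F$ be the closed span of $\pi(J_F)H$. This subspace is $Q$-invariant. On it, $\pi|_Q$ comes from a continuous representation of $G$, in which the projection valued measure $\mathsf E$ of $\Mat_{d,k}(\R)$ is carried by $\Omega$. We will show that
\begin{equation}\label{orthogonal}
H_F \perp \pi(g)H_{F'} \quad \text{unless } F' = F \text{ and } g \in Q.
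\end{equation}
This means that $J_F\, g\, J_{F'} = 0$ in these cases. Since $J_F$ is Morita equivalent to $C^*(S)$, the theorem then follows from Lemma \ref{induce}.

Fix $\xi \in H_F$ and $\eta \in H_{F'}$. In each of the two claims below, we find an abelian subgroup of $\Gamma$ for which $\xi$ and $\pi(g)\eta$ have mutually singular spectral measures.

Note first that $\mathsf E$ is absolutely continuous. Indeed, let $Z \subset \Omega$ be a Lebesgue null Borel set. By transitivity and Fubini's theorem, $\|\mathsf E(Z)\pi(h)\xi\| = 0$ for almost every $h \in \SL_d(\R)$. By continuity this also holds for $h = e$.

{\bf Claim 1.} Statement \eqref{orthogonal} holds if $gL = L$.

The stabilizer of $L$ in $\Gamma$ has the abelian normal subgroup $U = \Hom(\Z^n/L,L)$, which lies in $Q$ and in $Q'$. Its dual is the torus $\Hom(L_\R,\R^k)/\Hom(L,\Z^k)$. Let $E_F \subset \Hom(L_\R,\R^k)$ be the $dk$-dimensional subspace of maps vanishing on $\ker\rho$. The group $U$ maps to $G$ by $b \mapsto \rho \circ b$. So the spectral measure of $\xi$ is the image in the torus of an absolutely continuous measure on $E_F$. The spectral measure of $\pi(g)\eta$ is carried by the image of $g \cdot E_{F'}$, the space of maps vanishing on $g(\ker\rho')$.

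If $g \cdot E_{F'} \neq E_F$, then $E_F \cap (g \cdot E_{F'} + \Hom(L,\Z^k))$ is a countable union of proper affine subspaces of $E_F$. It is a null set, and the two spectral measures are singular. Otherwise $\ker\rho = g(\ker\rho')$, so that $\rho \circ g = h \circ \rho'$ for some $h \in \GL_d(\R)$. Then $h\cO'^d = \cO^d$. Since $\cO = \{t \in \R : t\cO^d \subset \cO^d\}$, we get $F' = F$, and then $g \in Q$.

{\bf Claim 2.} Statement \eqref{orthogonal} holds if $gL \neq L$.

The lattices $L$ and $gL$ are direct summands of $\Z^n$ of the same rank. So there is a linear form $f: \Z^n \to \Z$ which vanishes on $gL$ but not on $L$. Let $A = L \cap gL$, and embed $A$ in $\Gamma$ by the transvections
\[t_v(x) = x + f(x)v, \qquad v \in A.\]
Each $t_v$ preserves $L$. If $v \in \Z^m$, then $t_v \in N$, and $t_v$ fixes $\xi$. If $v \notin \Z^m$, then $t_v \notin Q$. For otherwise there would be $h \in \GL_d(\R)$ with $(h-1)\rho(x) = f(x)\rho(v)$ for all $x \in L$. The group $(h-1)\cO^d$ would then be non-zero and cyclic, although it is dense in the vector space $(h-1)\R^d$. So Claim 1, applied with $F' = F$, gives
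\[\langle \pi(t_v)\xi,\xi\rangle = \begin{cases} \|\xi\|^2 & \text{if } v \in \Z^m, \\ 0 & \text{otherwise.} \end{cases}\]
In other words, the spectral measure of $\xi$ for $A$ is a multiple of the Haar measure of the subtorus of $\widehat A$ dual to $A/(A \cap \Z^m) \cong \rho(A)$. As $A$ has corank at most $k$ in $L$, this subtorus has dimension at least $rd - k > d$.

On the other hand, $g^{-1}t_v g$ is the element $x \mapsto x + f(gx)\,g^{-1}v$ of $U$. Its image in $G'$ is a matrix of $\Mat_{d,k}(\R)$ which depends linearly on the vector $\rho'(g^{-1}v) \in \R^d$. Therefore
\[\langle \pi(t_v)\pi(g)\eta,\pi(g)\eta\rangle = \psi(\rho'(g^{-1}v)), \qquad v \in A,\]
for a continuous positive definite function $\psi$ on $\R^d$. By Bochner's theorem, the spectral measure of $\pi(g)\eta$ is carried by the image of a continuous morphism $\R^d \to \widehat A$. This image has Hausdorff dimension at most $d$, so it is null for the spectral measure of $\xi$.
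\end{proof}

\subsection{The simple ideals}

It remains to find simple ideals in $C^*(S)$. The next lemma is a variation on the pure infiniteness of boundary crossed products \cite{LS96, AD97}. More general results are proved in \cite{GGKN23}, but there is a short direct argument.

\begin{lem}\label{Hopf}
Let $\Theta < \GL_2(\R)$ be a discrete subgroup such that $\SL_2(\Z) \subset \Theta \subset \R^* \cdot \GL_2(\Z)$. Assume that $\Theta$ contains a scalar of modulus different from $1$. Then $C_0(\R^2 \setminus \{0\}) \rtimes \Theta$ is Morita equivalent to a unital, simple, nuclear, purely infinite C*-algebra.
\end{lem}
\begin{proof}
The scalars in $\Theta$ form a group $Z = \pm\lambda^\Z$, with $\lambda > 1$, which acts freely and properly on $Y = \R^2 \setminus \{0\}$. The quotient $X = Y/Z$ is compact, and our algebra is Morita equivalent to $\mathcal A = C(X) \rtimes (\Theta/Z)$. The group $\Theta/Z \subset \PGL_2(\Z)$ acts amenably on the projective line, hence on its extension $X$. So $\mathcal A$ is nuclear and the conditional expectation $\mathbb E: \mathcal A \to C(X)$ is faithful, see \cite[Chapters 4 and 5]{BO08}. The fixed points in $X$ of a non-trivial element come from its eigenlines, so they form a closed set with empty interior.

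The elements $\lambda^{-j}e_{12}(\lfloor\lambda^j\rfloor)$ of $\Theta$ converge to the matrix unit $E_{12}$, and their transposes converge to $E_{21}$. So for every $z \in Y$ there is a sequence $g_j \in \Theta$ converging to some $q \in \{E_{12},E_{21}\}$ with $qz \neq 0$.

In particular, the closure of $\Theta z$ contains a non-zero multiple $tv_0$ of a basis vector. It then contains $t\lambda^{-j}v$ for all $j$ and all primitive $v \in \Z^2$. These points are dense, since primitive vectors have positive density in large dilates of any disc. Thus $\Theta$ acts minimally on $Y$.

{\bf Claim.} For every non-empty open set $V \subset X$, there are a finite open cover $(U_i)$ of $X$ and elements $\gamma_i \in \Theta/Z$ such that the sets $\gamma_i U_i$ are pairwise disjoint and contained in $V$.

The set $V$ contains the image of a sector
\[V_I = \{t(\cos\phi,\sin\phi) \;:\; e^{-2\eps} < t/t_0 < e^{2\eps},\ \phi \in I\},\]
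where $I$ is an open interval of length less than $\pi$. Given $z \in Y$, take $g_j$ and $q$ as above. As $q$ has rank one, $z$ has a relatively compact open neighborhood $U_z$ with $q(\overline{U_z}) \subset [e^{-\eps},e^{\eps}] \cdot qz$. Let $I' \subset I$ be any non-empty open subinterval. By minimality, some $g \in \Theta$ maps the segment $[e^{-\eps},e^{\eps}] \cdot qz$ into $V_{I'}$, and then $gg_jU_z \subset V_{I'}$ for large $j$. To conclude, cover $X$ by the images of finitely many sets $U_z$, and assign to them pairwise disjoint subintervals $I'$.

Now let $a \in \mathcal A$ be positive and non-zero, scaled so that $\|\mathbb E(a)\| = 1$. Choose a finite sum $b = \sum b_\gamma u_\gamma$ with $\|a - b\| < 1/4$. Choose a non-empty open set $V$ on which $\mathbb E(a) > 3/4$, such that $\gamma V \cap V = \emptyset$ for every non-trivial $\gamma$ occurring in $b$. Apply the claim, take a partition of unity $(\phi_i)$ subordinate to $(U_i)$, and put $x = \sum_i u_{\gamma_i}\phi_i^{1/2}$. Then
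\[x^*x = 1, \qquad x^*bx = x^*\mathbb E(b)x, \qquad x^*\mathbb E(a)x \geq 3/4.\]
Hence $x^*ax \geq 1/4$ is invertible. Since $\mathcal A \neq \C$, it follows that $\mathcal A$ is simple and purely infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Take $r = 2$, $d = 3$ and $k = 2$, so that $n = 8 + m$. In \eqref{stabilizer}, $D$ is a unit $u \in \cO^\times$ and $c$ is a row vector. Thus $S = \R^2 \rtimes \Sigma$, where $\Sigma$ is the discrete group of pairs $(\gamma,u) \in \GL_2(\Z) \times \cO^\times$, subject to $\Nm(u)\det\gamma = 1$ if $m = 0$. It acts by $c \mapsto uc\gamma^{-1}$, hence on the dual plane by $z \mapsto u^{-1}\gamma z$.

So $C_0(\R^2 \setminus \{0\}) \rtimes \Sigma$ is an ideal of $C^*(S)$. The kernel of the action is the central subgroup $\{\pm(1,1)\}$. Therefore this ideal has $C_0(\R^2 \setminus \{0\}) \rtimes \Theta$ as a direct summand, where $\Theta = \{u^{-1}\gamma : (\gamma,u) \in \Sigma\}$. Since $F$ is real quadratic, $\cO^\times$ is discrete in $\R^*$, and $\Theta$ is discrete in $\GL_2(\R)$. It contains $\SL_2(\Z)$ and the scalar $u_0^2$.

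By Lemma \ref{Hopf} and Theorem \ref{open}, $C^*(\Gamma)$ has an ideal isomorphic to $\mathcal A \ot \cK$, with $\mathcal A$ simple, nuclear and purely infinite. Distinct real quadratic fields give distinct ideals.

(2) Take $r = 3$, $d = 3$ and $k = 1$, so that $n = 10 + m$. Let $\mathfrak U$ be $\cO^\times$ if $m \geq 3$, and the subgroup of units of norm $1$ if $m = 0$. Then \eqref{stabilizer} reads
\[S \cong \{\pm 1\} \times (\R^2 \rtimes \Delta_2), \qquad \Delta_2 = \{D \in \GL_2(\R) : \det D \in \mathfrak U\},\]
where $\SL_2(\R)$ is open in $\Delta_2$ and the first factor is generated by $(-1_3,-1)$. The non-trivial characters of $\R^2$ form an open $\Delta_2$-orbit with stabilizer $\R \rtimes \mathfrak U$. So $C^*(S)$ has an ideal Morita equivalent to $C^*(\R \rtimes \mathfrak U) = C_0(\R) \rtimes \mathfrak U$.

The invariant open set $\mathfrak U \cdot \R_{>0}$ gives in turn an ideal Morita equivalent to $C_0(\R_{>0}) \rtimes \mathfrak U_+$, where $\mathfrak U_+ = \mathfrak U \cap \R_{>0}$. By Dirichlet's theorem, $\mathfrak U_+$ is free abelian on two generators $u_1,u_2$. Dividing by $u_1^\Z$, we find that this last algebra is Morita equivalent to $A_\theta$, for the irrational number $\theta = \log u_2/\log u_1$. We conclude by Theorem \ref{open}.
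\end{proof}

\begin{proof}[Proof of Corollary \ref{characters}]
Let $I$ be one of the simple ideals given by Theorem \ref{main}. The open set of primitive ideals not containing $I$ is a single point, namely the annihilator of $I$. This point is the kernel of every factorial representation $\pi$ with $\pi(I) \neq 0$. Indeed such a $\pi$ is faithful on $I$, and $\pi(I)$ is weakly dense in $M = \pi(\Gamma)''$.

Assume that $\pi$ is traceable and $\pi(I) \neq 0$. Let $\mathfrak m$ be the algebraic ideal of $M$ spanned by the positive elements of finite trace. The preimage $I_\tau \subset C^*(\Gamma)$ of its norm closure is an ideal with $\pi(I_\tau) \neq 0$. Hence $I_\tau I \neq 0$, and $I \subset I_\tau$ by simplicity. A projection in the norm closure of $\mathfrak m$ belongs to $\mathfrak m$. So $\tau \circ \pi$ takes a finite non-zero value on every non-zero projection of $I$.

(1) If $I$ is purely infinite, it contains equivalent projections $p,q$ with $q \lneq p$. We would get $\tau(\pi(p-q)) = 0$, which is absurd. So every traceable representation vanishes on $I$, and in particular on $p$. Distinct simple ideals give distinct isolated points.

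(2) The ideal $I \cong A_\theta \ot \cK$ has a non-zero densely defined lower semi-continuous trace, unique up to scaling. The associated representation generates a factor of type II$_\infty$, and it extends to a traceable representation $\pi$ of $\Gamma$. Let $\pi'$ be a traceable representation which weakly contains $\pi$. Then $\pi'(I) \neq 0$, so by the above its character restricts on $I$ to a multiple of the same trace. Thus $\pi$ and $\pi'$ are quasi-equivalent on $I$ \cite[Chapter 6]{Di77}, hence on $C^*(\Gamma)$.
\end{proof}

\begin{rem}\label{free}
The failure of separation does not pass from a subgroup or a quotient to the ambient group. In fact, for every countable group $\Lambda$, the irreducible traceable representations of $\Lambda \ast \Z$ separate the points of $C^*(\Lambda \ast \Z)$.

To see this, take $x \in \C[\Lambda \ast \Z]$ and a unit vector $\xi$ in a representation $\pi$, with $\|\pi(x)\xi\|$ close to $\|x\|$. Let $K$ be the span of the finitely many vectors, including $\xi$, that appear when $\pi(x)\xi$ is computed letter by letter. Without changing $\pi(x)\xi$, we may replace the image of the generator of $\Z$ by a unitary which preserves $K$ and is the identity on $K^\perp$. After a small perturbation, this unitary has no fixed vector in $K$. The projection onto $K$ then belongs to the image of $C^*(\Lambda \ast \Z)$. So $K$ generates a finite sum of irreducible traceable representations, and in one of them $x$ has norm close to $\|x\|$.
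\end{rem}

\end{document}
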